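\documentclass[letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{float}
\floatstyle{ruled}
\newfloat{algorithm}{htbp}{loa}
\floatname{algorithm}{Algorithm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Res}{Res}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\calA}{\mathcal A}
\newcommand{\tO}{\widetilde O}

\title{Linear-Size Spectral Sparsification in Linear Time\\ for Slightly Dense Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds, with high probability, a
$(1\pm\eps)$-spectral sparsifier with $O(n/\eps^2)$ edges in any positively
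weighted graph with $n$ vertices and $m$ edges. For all $0<\eps<1$ it runs in
worst-case time
\[
 O\!\left(m+n\log^2 n\,(\log\log n)^{O(1)}\min\{\eps^{-2},\log^9 n\}\right).
\]
The previous bound was
$O(\eps^{-3}[m\log^2 n+n\log^3 n\,(\log\log n)^4])$. Our algorithm takes
linear time at every accuracy when $m\ge n\log^{12}n$, and on every graph when
$\eps\le\log^{-5}n$. It uses two partial colorings. On a dense graph we draw a
random sign for each edge and subtract the mean signs at its endpoints. A
smoothing argument shows that the resulting error obeys a matrix concentration
inequality with no logarithmic loss. On a sparse graph we run a random walk
that tests each edge against only $O(\log\log n)$ powers of the error matrix.
The test controls the low moments, and it ensures that a step changes the
extreme eigenvalues only in second order.
\end{abstract}

\section{Introduction}\label{sec:intro}

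The Laplacian $L_G$ of a weighted undirected graph gives each vertex function
$f$ the energy
\[
 f^\top L_Gf=\sum_{uv\in E(G)}w_{uv}\bigl(f(u)-f(v)\bigr)^2 .
\]
A reweighted subgraph $H$ is an \emph{$\eps$-sparsifier}, or has
\emph{relative error} $\eps$, if
$(1-\eps)L_G\preceq L_H\preceq(1+\eps)L_G$. We show that a sparsifier of
optimal size can be found in the time needed to read the graph, plus
$n\log^{O(1)}n$, uniformly in $\eps$.

\begin{theorem}\label{thm:main}
Let $G$ have $n$ vertices, $m$ edges, and positive real weights, and let
$0<\eps<1$. A randomized algorithm finds an $\eps$-sparsifier of $G$ with
$O(n/\eps^2)$ edges, with high probability, in worst-case time
\[
 O\!\left(m+n\log^2 n\,(\log\log n)^{O(1)}\min\{\eps^{-2},\log^9 n\}\right).
\]
The time is $O(m+n)$ if $m\ge n\log^{12}n$ or if $\eps\le\log^{-5}n$.
\end{theorem}

The ideal bound is $O(m+n)$ for all inputs. We do not reach it when $m/n$ and
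$1/\eps$ are both below these polylogarithmic thresholds. For constant $\eps$,
the excess term is within iterated logarithms of the setup time of the
Laplacian solver that we use.

\paragraph{Partial colorings.}
As in \cite{RR,JRT,V}, each \emph{phase} deletes a constant fraction of the
edges and reweights the others. Suppose a phase on $p$ edges has relative
error $O(\sqrt{n/p})$ and takes $O(p)$ time. Both quantities then sum
geometrically, and we reach $O(n/\eps^2)$ edges with error $\eps$ in $O(m)$
time. After a change of coordinates, edge $e$ is a vector $a_e$ with
$\sum_ea_ea_e^\top\preceq I$, and multiplying each $w_e$ by $1+x_e$ has error
$O(\|\sum_ex_ea_ea_e^\top\|)$. Independent signs on the shorter half of the
vectors give error $O(\sqrt{n\log n/p})$. We remove the factor $\sqrt{\log n}$
in two ways, according to the density.

\paragraph{Centering random signs.}
A randomly signed sum of matrices $Y_e$ satisfies a norm bound without the
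logarithm if the map $x\mapsto\sum_ex_eY_e$ is small in Frobenius norm
\cite{BBvH,BvH}. The edge matrices fail this condition, because all edges at a
vertex share a diagonal term. On half the edges of a dense graph this is the
only obstruction. To see why, write $a_e=\sqrt{w_e}(z_u-z_v)$ and move each
point $z_u$ to the mean of its neighbors in one weight class. The edge vectors
become much shorter on average (Lemma~\ref{lem:smooth}). The part removed from
$a_e$ is a difference of two vectors that belong to its endpoints. Their
diagonal terms cancel if the weight changes at each vertex sum to nearly zero.
We achieve this in two scans by subtracting from each sign the mean signs at
its endpoints.

\paragraph{A walk with short tests.}
Centering needs polylogarithmic degrees. Below that density we run a random
walk in the cube. An edge moves only if the first $O(\log\log n)$ powers of
the scaled error matrix keep $a_e$ short. This rule bounds the low moments of
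the error, and those bounds imply that few edges fail the test. The rule also
makes every moving edge nearly orthogonal to the extreme eigenvectors, so a
perturbation bound controls the norm. We never compute a power of order
$\log n$, and for constant $\eps$ the walk has only $(\log\log n)^{O(1)}$
steps.

\paragraph{Sampling at constant cost per edge.}
Before the walk we sample edges by effective resistance. Reading a resistance
from a sketch would cost $\Theta(\log n)$ per edge. We instead read one random
coordinate per trial, and compute the exact sampling probability only for the
selected edges. A low-stretch tree tells us how many trials each edge needs.

\paragraph{Comparison with prior work.}
Resistance sampling \cite{SS} gives $O(n\log n/\eps^2)$ edges. Koutis, Levin,
and Peng \cite{KLP} reached that size in $O(m)$ time for constant $\eps$ and
$m\ge n\log^{10+o(1)}n$. Batson, Spielman, and Srivastava \cite{BSS} proved
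that $O(n/\eps^2)$ edges suffice. Lee and Sun \cite{LS} found such sparsifiers
in time $m(\eps^{-1}\log n)^{O(1)}$. Jambulapati, Reis, and Tian \cite{JRT}
lowered this to $m\eps^{-7/2}\log^{O(1)}n$, using the partial colorings of
Reis and Rothvoss \cite{RR}. The best earlier bound that we know is Vaughn's
\cite{V},
\[
 O\!\left(n+\eps^{-3}\bigl[m\log^2 n+n\log^3 n\,(\log\log n)^4\bigr]\right).
\]
Theorem~\ref{thm:main} removes the whole factor $\eps^{-3}\log^2n$ from the
term in $m$. It improves the other term by a factor of at least
$\eps^{-1}\log^{1-o(1)}n$.

Several of our steps adapt earlier ideas. The test in our walk is a truncated
form of the barrier tests in \cite{BSS,RR} and \cite[Lemma~3]{V}. Random signs
with a degree correction, applied in resistance clusters of one weight class,
appear in Eulerian sparsification \cite{JSSTZ,PSZZ}. The nearly linear-time
algorithms there lose at least one logarithm in size. Bansal, Jiang, and Meka
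\cite{BJM} remove a few directions from a coloring in order to apply
\cite{BBvH}, and centering serves the same purpose here. Our sampler combines
repeated halving \cite{CLM} with a low-stretch tree of an earlier sparsifier,
as in \cite{KLP}.

\section{Preliminaries}\label{sec:prelim}

We use $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_F$ for
the Frobenius norm. For symmetric $X$ put $\|X\|_{2j}=(\Tr X^{2j})^{1/(2j)}$.
The notation $\tO$ hides only powers of $\log\log n$. We assume that $n$
exceeds a large constant. If the relative errors of successive reweightings
sum to $\rho\le1/2$, their composition has relative error at most $2\rho$.

``With high probability'' means with failure probability at most $n^{-c}$ for
any fixed $c$, on which the other constants may depend. We use polynomially
many such events, each conditional on the earlier random choices, so we may
assume that all of them occur. Aborting a run that exceeds the claimed time
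makes the time bounds hold in the worst case.

We count real arithmetic, square roots, random draws, and operations on
$O(\log n)$-bit words at unit cost. We also read the binary exponent
$\lfloor\log_2x\rfloor$ of a number $1\le x\le n^{O(1)}$ at unit cost. Using
binary search for this would change the term $m$ in the running time to
$m\log\log n$.

\paragraph{Random signs.}
We need three known bounds on signed matrix sums.

\begin{lemma}\label{lem:signs}
Let $Y_1,\dots,Y_p$ be symmetric matrices of dimension $n^{O(1)}$ with
$\sum_iY_i^2\preceq s^2I$ and $\|\sum_ix_iY_i\|_F\le\nu\|x\|$ for all $x$. Let
$S=\sum_i\sigma_iY_i$ for independent uniform signs $\sigma_i$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $\E\Tr S^{2j}\le(2j)^j\Tr\bigl[(\sum_iY_i^2)^j\bigr]$ for every integer
$j\ge1$.
\item With high probability, $\|S\|=O(s\sqrt{\log n})$.
\item With high probability, $\|S\|=O(s+\nu\log^2n)$.
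\end{enumerate}
\end{lemma}

Part (a) is the noncommutative Khintchine inequality \cite{MJCFT}, and (b) is
in \cite{Tro}. For (c), note that $\|Y_i\|\le\nu$ and that the covariance
matrix of the entries of $S$ has norm at most $\nu^2$. In dimension $d$,
\cite[Corollary~2.2]{BBvH} and \cite[Corollary~2.7]{BvH} therefore give
\[
 \|S\|\le2s+O\bigl((s\nu)^{1/2}\log^{3/4}d+\nu t^{1/2}
       +\nu^{1/3}s^{2/3}t^{2/3}+\nu t\bigr)
\]
except with probability $de^{-t}$. Take $t=\Theta(\log n)$ and apply AM--GM.

To bound $\nu$ we use the following inequality. If
$\sum_iy_iy_i^\top\preceq\kappa^2I$, then
\begin{equation}\label{eq:frob}
 \Bigl\|\sum_ix_ig_iy_i^\top\Bigr\|_F\le\kappa\,\|x\|\max_i\|g_i\| .
\end{equation}
Indeed, the sum is the matrix with columns $x_ig_i$ times the matrix with rows
$y_i^\top$, and the latter has norm at most $\kappa$.

We also use two other standard bounds, both holding with high probability. By
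matrix Bernstein \cite{Tro}, independent symmetric mean-zero matrices $Z_i$ of
dimension $n^{O(1)}$, with $\|Z_i\|\le r$ and $\sum_i\E Z_i^2\preceq s^2I$,
have a sum of norm $O(s\sqrt{\log n}+r\log n)$. By Talagrand's inequality
\cite[Theorem~6.10]{BLM}, a convex $\lambda$-Lipschitz function of independent
signs exceeds its mean by at most $O(\lambda\sqrt{\log n})$.

\paragraph{Sketches.}
A \emph{sketch} $\Xi$ has $q=\Theta(\log n)$ rows and independent uniform
entries $\pm q^{-1/2}$. For each fixed vector $y$, with high probability,
\begin{equation}\label{eq:sketch}
 \tfrac12\|y\|^2\le\|\Xi y\|^2\le2\|y\|^2,\qquad
 \#\bigl\{j:q(\Xi y)_j^2\ge\tfrac12\|y\|^2\bigr\}\ge q/24 .
\end{equation}
The first bound is from \cite{Ach}. For the second, each coordinate qualifies
independently with probability at least $1/12$ by Paley--Zygmund.

\paragraph{Whitening.}
Write $L=\sum_ew_eb_eb_e^\top$, where $b_e=\mathbf e_u-\mathbf e_v$ for
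$e=uv$. A \emph{whitening map} for $L$ is a linear map $R$ with
$O(n\log n)$ rows such that $R$ and $R^\top$ take $O(n\log n)$ time to apply
and
\[
 \alpha L^\dagger\preceq R^\top R\preceq L^\dagger
\]
for an absolute constant $\alpha>0$. The next lemma is derived in
\cite[Section~5]{V}, with $\alpha=1/1152$, from the solver of Kyng et
al.~\cite[full version, Lemmas~H.1, I.3, and~I.5]{KLPSS}.

\begin{lemma}\label{lem:whiten}
For a graph with $p$ edges and arbitrary positive weights, a whitening map can
be constructed with high probability in $O(p\log n+n\log^2n)$ time.
\end{lemma}

Given $R$, put $a_e=\sqrt{w_e}\,Rb_e$ and $\calA(x)=\sum_ex_ea_ea_e^\top$. The
squared singular values of $RL^{1/2}$ on $\im L$ lie in $[\alpha,1]$. Hence
\begin{equation}\label{eq:iso}
 \sum_ea_ea_e^\top\preceq I,\qquad\sum_e\|a_e\|^2\le n,
\end{equation}
and the weights $(1+x_e)w_e$ have relative error at most
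$\|\calA(x)\|/\alpha$. A product by $\calA(x)$ takes $O(p+n\log n)$ time. So
does computing the inner products of one vector with all the $a_e$.

\section{Coloring a dense graph}\label{sec:dense}

\begin{theorem}[Dense coloring]\label{thm:dense}
Suppose we are given a simple graph with $p\ge n\log^9n$ edges and weights in
$[1,n^{O(1)}]$, together with a whitening map. In $O(p)$ time we can multiply
each weight by a number in $\{0\}\cup[1,2]$ so that, with high probability, at
least $p/5$ edges disappear and the relative error is $O(\sqrt{n/p})$.
\end{theorem}

Throughout this section $\delta=n/p\le\log^{-9}n$.

\paragraph{Separating the weights.}
Group the edges into $O(\log n)$ classes by $\lfloor\log_2w_e\rfloor$, and give
each class its own copy of the vertex set. The edges now form a simple graph
on $N=O(n\log n)$ copies, which we call \emph{nodes}. A node $u$ of class $i$
has scale $\omega_u=2^i$. Its position is $z_u=R\mathbf e_u$, where
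$\mathbf e_u$ is the unit vector of the underlying vertex. Thus
$a_e=\sqrt{w_e}(z_u-z_v)$ for $e=uv$.

Let $D=\lfloor p/(10N)\rfloor$, so that $1/D=O(\delta\log n)$. To \emph{prune}
an edge set, repeatedly remove all edges at a node that has fewer than $D$ of
them. This takes $O(p)$ time and removes at most $p/10$ edges. In a pruned
set, each edge carries at most a $2/D$ fraction of the weighted degree of
either endpoint. We ignore isolated nodes.

\paragraph{Smoothing the positions.}
For a pruned set $F$ with weighted degrees $d_u$, define
\[
 \bar z_u=\sum_{v:\,uv\in F}\frac{w_{uv}}{d_u}z_v,\qquad
 c_u=z_u-\bar z_u,\qquad
 g_e=\sqrt{w_e}(\bar z_u-\bar z_v).
\]
Then $a_e=\sqrt{w_e}(c_u-c_v)+g_e$ for every $e=uv$ in $F$.

\begin{lemma}\label{lem:smooth}
We have $\sum_ud_uc_uc_u^\top\preceq2I$ and
$\sum_{e\in F}\|g_e\|^2\le8p/D^2$. Also $\sum_ud_u\|c_u\|^2\le2n$.
\end{lemma}

\begin{proof}
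The vector $c_u$ is a weighted mean of the differences $z_u-z_v$. Jensen's
inequality gives $d_uc_uc_u^\top\preceq\sum_{e\ni u}a_ea_e^\top$. Summing over
$u$ and using \eqref{eq:iso} proves both claims about $c_u$.

Let $\mathsf D$ and $\mathsf A$ be the weighted degree and adjacency matrices
of $F$ on the nodes, and let $Z$ have columns $z_u$. Put
$\mathsf N=\mathsf D^{-1/2}\mathsf A\mathsf D^{-1/2}$ and
$U=Z\mathsf D^{1/2}(I-\mathsf N)^{1/2}$. Then
$UU^\top=\sum_{e\in F}a_ea_e^\top\preceq I$. The smoothed positions are the
columns of $Z\mathsf A\mathsf D^{-1}$, so
\[
 \sum_{e\in F}g_eg_e^\top
 =Z\mathsf A\mathsf D^{-1}(\mathsf D-\mathsf A)\mathsf D^{-1}\mathsf AZ^\top
 =U\mathsf N^2U^\top .
\]
The trace is at most $\Tr\mathsf N^2$. Since $F$ is simple,
$\Tr\mathsf N^2=2\sum_{uv\in F}w_{uv}^2/(d_ud_v)\le8p/D^2$.
\end{proof}

We need these average bounds to hold edge by edge. The following lemma, proved
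in Section~\ref{sec:select}, finds such edges.

\begin{lemma}\label{lem:select}
In $O(p)$ time we can find, with high probability, pruned sets $A\subseteq F$
with $|A|\ge p/2$ and the following property. With $c_u$ and $g_e$ defined
from $F$, every $e=uv$ in $A$ satisfies
\[
 w_e\|c_u\|^2+w_e\|c_v\|^2=O(\delta),\qquad
 \|g_e\|=O\bigl(\sqrt\delta/\log^2n\bigr).
\]
In particular $\|a_e\|^2=O(\delta)$.
\end{lemma}

\paragraph{The coloring.}
Algorithm~\ref{alg:dense} changes only the edges of $A$. In the algorithm and
its analysis, all sums over edges or neighbors refer to $A$, and $d'_u\le d_u$
is the weighted degree in $A$.

\begin{algorithm}
\caption{Centered random signs}\label{alg:dense}
\begin{enumerate}[itemsep=2pt,topsep=3pt]
\item Find $A$ by Lemma~\ref{lem:select}. Draw independent uniform signs
$\sigma_e$ for $e\in A$.
\item At each node set $\bar\sigma_u\gets\sum_{e\ni u}w_e\sigma_e/d'_u$.
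\item With $\eta=1/\log n$, set
$x_e\gets\sigma_e-\bar\sigma_u-\bar\sigma_v$ and $\mu_e\gets1+(1-\eta)x_e$ for
each $e=uv$ in $A$.
\item If $\sigma_e=1$, multiply $w_e$ by $\mu_e$. If $\sigma_e=-1$,
independently keep $e$ unchanged with probability $\mu_e$, and delete it
otherwise.
\end{enumerate}
\end{algorithm}

We first show that $\|\calA(x)\|=O(\sqrt\delta)$. Separating the diagonal
terms gives
\begin{equation}\label{eq:split}
 \calA(x)=\sum_ut_uc_uc_u^\top+\sum_ex_eY_e,
\end{equation}
where $t_u=\sum_{e\ni u}w_ex_e$ and
$Y_e=a_ea_e^\top-w_e(c_uc_u^\top+c_vc_v^\top)$.

\paragraph{The diagonal terms.}
The contributions of $\sigma_e$ and $\bar\sigma_u$ to $t_u$ cancel, leaving
\[
 \frac{t_u}{d'_u}=-\sum_{v}\frac{w_{uv}}{d'_u}\bar\sigma_v .
\]
The coefficients of this average have squared sum at most $2/D$, and so do
those of each $\bar\sigma_v$. Each sign occurs in only two of the
$\bar\sigma_v$. Thus $t_u/d'_u$ is a combination of independent signs whose
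coefficients have squared sum at most $8/D^2$. Hoeffding's inequality gives
$|t_u|=O(d_u\sqrt{\log n}/D)$ for every $u$. By Lemma~\ref{lem:smooth}, the
first sum in \eqref{eq:split} has norm $O(\sqrt{\log n}/D)=O(\sqrt\delta)$.

\paragraph{The remaining terms.}
We bound the parameters $s$ and $\nu$ of Lemma~\ref{lem:signs} for the
matrices $Y_e$. Each $Y_e$ is a signed sum of three positive semidefinite
matrices of norm $O(\delta)$. Therefore
\[
 \sum_eY_e^2\preceq O(\delta)\Bigl(\sum_ea_ea_e^\top
     +\sum_ud_uc_uc_u^\top\Bigr)\preceq O(\delta)I .
\]
Next put $y_e=\sqrt{w_e}(c_u-c_v)$. Lemma~\ref{lem:smooth} gives
$\sum_ey_ey_e^\top\preceq4I$, and expanding $a_e=y_e+g_e$ gives
\[
 Y_e=g_ea_e^\top+y_eg_e^\top-w_e(c_uc_v^\top+c_vc_u^\top).
\]
Take any coefficients $\xi_e$. By \eqref{eq:frob}, the first two terms
contribute at most $3\|\xi\|\max_e\|g_e\|$ to $\|\sum_e\xi_eY_e\|_F$. The last
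term contributes $\|CMC^\top\|_F$, where $C$ has columns $\sqrt{d_u}c_u$, and
$M$ is symmetric with entries $\xi_ew_e/\sqrt{d_ud_v}$ on the edges and zeros
elsewhere. Here $\|C\|^2\le2$ and $\|M\|_F\le2\sqrt2\,\|\xi\|/D$. We may
therefore take $s=O(\sqrt\delta)$ and $\nu=O(\sqrt\delta/\log^2n)$.

Centering changes these parameters only by a constant factor. Write
$x=Q\sigma$. The absolute row sums of $Q$ are at most $3$. Its absolute column
sums are at most $5$, since the weights at a node are within a factor of two.
Hence $\|Q\|\le4$. Now $\sum_ex_eY_e=\sum_f\sigma_fY'_f$ with
$Y'_f=\sum_eQ_{ef}Y_e$, and
\[
 \sum_f(Y'_f)^2=\sum_{e,e'}(QQ^\top)_{ee'}Y_eY_{e'}\preceq16\sum_eY_e^2,\qquad
 \Bigl\|\sum_f\xi_fY'_f\Bigr\|_F\le\nu\|Q\xi\|\le4\nu\|\xi\| .
\]
Lemma~\ref{lem:signs}(c) bounds the second sum in \eqref{eq:split} by
$O(s+\nu\log^2n)=O(\sqrt\delta)$.

\paragraph{Rounding.}
By Hoeffding's inequality, $|\bar\sigma_u|=O(\sqrt{\log n/D})\le\eta/2$ at
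every node. Thus $\mu_e\in[1,2]$ when $\sigma_e=1$, and $\mu_e\in[0,2\eta]$
when $\sigma_e=-1$. Given $\sigma$, the error matrix after the last step has
mean $(1-\eta)\calA(x)$. Its deviation from the mean is a sum of independent
terms of norm $O(\delta)$ and total variance at most $O(\eta\delta)I$. Matrix
Bernstein bounds the deviation by
$O(\sqrt{\eta\delta\log n}+\delta\log n)=O(\sqrt\delta)$. Finally, Chernoff
bounds show that $(1/2-o(1))|A|\ge p/5$ edges are deleted. This proves
Theorem~\ref{thm:dense}.

\subsection{Selecting the edges}\label{sec:select}

We cannot afford to read a whole sketch for each edge. A randomly shifted grid
lets us certify that an edge is short by comparing two labels.

\paragraph{The grid test.}
Suppose the nodes have positions $y_u\in\R^q$, and a set of at most $p$ edges
satisfies $\sum_{uv}w_{uv}\|y_u-y_v\|^2\le p\lambda^2$. For the class of scale
$\omega$, take a uniformly shifted cubic grid of side
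$40\lambda\sqrt{q/\omega}$. It separates two points with probability at most
their $\ell_1$ distance divided by the side. For an edge $uv$ this is at most
$\sqrt{w_{uv}}\|y_u-y_v\|/(40\lambda)$. By Cauchy--Schwarz, at most $p/40$
edges are cut in expectation, and so at most $p/20$ with probability at least
$1/2$.

Draw $O(\log n)$ independent choices of the shifts. Estimate the number of cut
edges for each to within $p/50$ from $O(\log n)$ random edges, and use the
choice with the least estimate. With high probability it cuts at most $p/10$
edges, which we discard. Every other edge lies in one cell, so
\[
 \sqrt{w_{uv}}\,\|y_u-y_v\|=O(\lambda\log n).
\]
In both uses below the coordinates and $1/\lambda$ are at most $n^{O(1)}$. We
locate cells by binary search and label them by sorting, so the test takes
$O(p+n\log^3n)$ time.

\begin{proof}[Proof of Lemma~\ref{lem:select}]
Draw a sketch $\Xi$, and compute all $\Xi z_u$ with $q$ applications of
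$R^\top$. By \eqref{eq:sketch} and \eqref{eq:iso}, the grid test applies to
these points with $\lambda=\sqrt{2\delta}$. Run it and prune the result to get
$F$. Then $|F|\ge8p/10$ and $\|a_e\|=O(\sqrt\delta\log n)$ for $e\in F$.

We approximate the smoothed positions by sampling. Let
$r=\lceil\log^7n\rceil$. At each node $u$ draw $r$ independent neighbors in
$F$ with probabilities $w_{uv}/d_u$, and let $\tilde z_u$ be the mean of their
positions. Every neighbor lies within $O(\sqrt{\delta/\omega_u}\log n)$ of
$z_u$, and hence of $\bar z_u$. Hoeffding's inequality for vectors gives
\begin{equation}\label{eq:mean-each}
 \sqrt{\omega_u}\,\|\tilde z_u-\bar z_u\|
 =O\bigl(\sqrt\delta\log n\,\sqrt{\log n/r}\bigr)
 =O\bigl(\sqrt\delta/\log^2n\bigr).
\end{equation}
The variables $d_u\|\tilde z_u-\bar z_u\|^2$ are independent, and their means
sum to at most $(2/r)\sum_e\|a_e\|^2\le2n/r$. Since $d_u\le2n\omega_u$, each
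is always at most $O(n\delta\log^2n)=O(n/\log^7n)$. A Chernoff bound gives
\begin{equation}\label{eq:mean-total}
 \sum_ud_u\|\tilde z_u-\bar z_u\|^2=O(n/\log^6n).
\end{equation}

Draw a fresh sketch $\Xi'$, compute all $\Xi'z_u$, and average them to obtain
all $\Xi'\tilde z_u$. Including the draws of neighbors, this takes
$O(p+Nr\log n)=O(p)$ time. Since $8p/D^2=O(n/\log^7n)$,
Lemma~\ref{lem:smooth} and \eqref{eq:mean-total} give
\[
 \sum_{uv\in F}w_{uv}\|\Xi'(\tilde z_u-\tilde z_v)\|^2=O(n/\log^6n),\qquad
 \sum_ud_u\|\Xi'(z_u-\tilde z_u)\|^2\le10n .
\]
By the first bound we may run the grid test on $F$ and the points
$\Xi'\tilde z_u$, with $\lambda=\Theta(\sqrt\delta/\log^3n)$. Next discard
every edge $e$ that has an endpoint $u$ with
$w_e\|\Xi'(z_u-\tilde z_u)\|^2>100\delta$. By the second bound there are at
most $p/10$ of these. Prune the remaining edges to get $A$. Each of the last
three steps loses at most $p/10$ edges, so $|A|\ge p/2$. By
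\eqref{eq:sketch}, the edges of $A$ satisfy the claimed bounds with $\tilde z$
in place of $\bar z$. Equation \eqref{eq:mean-each} transfers them to
$\bar z$.
\end{proof}

\section{Coloring a sparse graph}\label{sec:walk}

The second coloring works at every density, and its error bound uses only
\eqref{eq:iso}. Put $k=\lceil3\log_2\log n\rceil$.

\begin{theorem}[Coloring by a walk]\label{thm:walk}
Suppose we are given a graph with $n\le p\le n^2$ edges, a whitening map, and
an integer $B$ with $k^4\le B\le\log n$. In time
$O(B^2k\log n\,(p+n\log n))$ we can find, with high probability, a vector
$x\in[-1,1]^p$ of integer multiples of $1/B$ such that at least $p/4$
coordinates equal $-1$ and
\[
 \|\calA(x)\|=O\!\left(\sqrt{n/p}
     +B^{-1}\min\bigl\{1,\sqrt{n\log n/p}\bigr\}\right).
\]
\end{theorem}

\paragraph{The walk.}
In this section put
\[
 \delta=32n/p,\qquad h=1/B,\qquad T=8B^2,\qquad
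 \theta_t^2=512\,\delta\,(1+h^2)^t .
\]
Then $\theta=\theta_T$ is $\Theta(\sqrt\delta)$. Let $x_t$ be the position
before step $t$, and let $X_t=\calA(x_t)/\theta_t$. The \emph{score} of an
edge at this step is
\[
 s_e=\sum_{i=0}^k\|X_t^ia_e\|^2 .
\]
This is a truncation of the series for $a_e^\top(I-X_t^2)^{-1}a_e$, but we do
not require $\|X_t\|<1$. Algorithm~\ref{alg:walk} moves only edges of small
score. A step takes $kq$ matrix products and $(k+1)q$ edge scans, which gives
the stated running time.

\begin{algorithm}
\caption{The walk}\label{alg:walk}
\begin{enumerate}[itemsep=2pt,topsep=3pt]
\item Set $x_0\gets0$. For $t=0,\dots,T-1$, do the following.
\begin{enumerate}[label=(\alph*),itemsep=2pt]
\item With a fresh sketch $\Xi$, compute
$\hat s_e=\sum_{i=0}^k\|\Xi X_t^ia_e\|^2$ for all $e$.
\item Let $A_t$ be the set of edges with $|x_{t,e}|<1$ and
$\hat s_e\le\delta/2$.
\item Draw independent uniform signs $\sigma_e$ for $e\in A_t$, and put
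$\sigma_e=0$ elsewhere. Set $x_{t+1}\gets x_t+h\sigma$.
\item If at least $p/2$ coordinates of $x_{t+1}$ are $\pm1$, return one of
$\pm x_{t+1}$ that has at least $p/4$ coordinates equal to $-1$.
\end{enumerate}
\item Report failure.
\end{enumerate}
\end{algorithm}

By \eqref{eq:sketch}, $s_e/2\le\hat s_e\le2s_e$. Every moving edge therefore
has $\|a_e\|^2\le s_e\le\delta$. The next lemma is proved in
Section~\ref{sec:moments}.

\begin{lemma}\label{lem:moments}
With high probability, $\Tr X_t^{2j}\le n/(j+1)^2$ at every step $t$ and for
every $1\le j\le k$.
\end{lemma}

\paragraph{Stopping the walk.}
Lemma~\ref{lem:moments} and \eqref{eq:iso} give
$\sum_es_e\le n\sum_{i\ge0}(i+1)^{-2}\le2n$. Thus at most
$4n/(\delta/2)=p/4$ edges fail the score test, and $|A_t|\ge p/4$ until the
walk stops. By Hoeffding's inequality,
\[
 \|x_{t+1}\|^2-\|x_t\|^2=h^2|A_t|+2h\langle x_t,\sigma\rangle
 \ge h^2p/4-O\bigl(h\sqrt{p\log n}\bigr)\ge h^2p/8 .
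\]
The walk stays in the cube because $1/h$ is an integer. After $T$ steps we
would have $\|x_T\|^2\ge p$, with every coordinate at an endpoint. So the
algorithm returns within $T$ steps.

\paragraph{The extreme eigenvalues.}
Low moments alone do not bound the norm well enough. Fix a step, write
$M=\calA(x_t)$ and $\Delta=h\calA(\sigma)$, and let $P$ project onto the
eigenvectors of $M$ whose eigenvalues exceed $2\theta$ in absolute value. Put
$P'=I-P$. Since $P\preceq4^{-k}X_t^{2k}$, every moving edge satisfies
\[
 \|Pa_e\|\le2^{-k}\sqrt\delta\le\sqrt\delta/\log^3n .
\]
We claim that, for a constant $C$ and with high probability,
\begin{equation}\label{eq:blocks}
 \|\Delta\|\le J:=Ch\min\bigl\{1,\sqrt{\delta\log n}\bigr\},\qquad
 \|P\Delta P\|\le Ch^2\sqrt\delta,\qquad
 \|P\Delta P'\|\le Ch\sqrt\delta .
\end{equation}
The first bound follows from \eqref{eq:iso} and Lemma~\ref{lem:signs}(b) with
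$s=h\sqrt\delta$. The second follows from the same lemma with
$s=h\sqrt\delta/\log^3n$, since $h\ge1/\log n$. For the third, let
$Y_e=h(Pa_ea_e^\top P'+P'a_ea_e^\top P)$ for $e\in A_t$. As $PP'=0$,
\[
 \sum_eY_e^2
 =h^2\sum_e\bigl(\|P'a_e\|^2Pa_ea_e^\top P+\|Pa_e\|^2P'a_ea_e^\top P'\bigr)
 \preceq h^2\delta I .
\]
By \eqref{eq:frob} we may take $\nu=2h\sqrt\delta/\log^3n$, and
Lemma~\ref{lem:signs}(c) gives the claim.

Suppose $\|M\|\le\Lambda$, where $\Lambda\ge3\theta+J$. For a unit vector $y$,
the bounds \eqref{eq:blocks} give
\begin{align*}
 |y^\top(M+\Delta)y|
 &\le\Lambda\|Py\|^2+(2\theta+J)\|P'y\|^2
      +Ch^2\sqrt\delta+2Ch\sqrt\delta\,\|P'y\|\\
 &\le\Lambda+Ch^2\sqrt\delta
      +\bigl(2Ch\sqrt\delta\,\|P'y\|-\theta\|P'y\|^2\bigr)\\
 &\le\Lambda+Ch^2\sqrt\delta+C^2h^2\delta/\theta .
\end{align*}
Each step therefore raises the bound $\Lambda$ by $O(h^2\sqrt\delta)$. Start
from $\Lambda=3\theta+J$. After at most $8/h^2$ steps the norm is at most
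$J+O(\sqrt\delta)$. This proves Theorem~\ref{thm:walk}.

\subsection{Bounding the low moments}\label{sec:moments}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
We use induction on $t$, starting from $X_0=0$. Condition on everything before
the signs of step $t$, and fix $j$. Put
\[
 X=X_t,\qquad E=h\calA(\sigma)/\theta_t,\qquad
 \eta^2=h^2\delta/\theta_t^2\le h^2/512,\qquad \Gamma^{2j}=n/(j+1)^2 .
\]
Since $X_{t+1}=(X+E)/\sqrt{1+h^2}$, it suffices to show that
$\|X+E\|_{2j}\le\Gamma(1+h^2/8)$ with high probability. Expand
$\E\Tr(X+E)^{2j}$ into words in $X$ and $E$. The word with no $E$ contributes
at most $\Gamma^{2j}$. Words with an odd number of factors $E$ have mean zero.

Write $\mu_i(e)=a_e^\top X^ia_e$. The words with two factors $E$ contribute
\begin{equation}\label{eq:second}
 j\sum_{i+l=2j-2}\E\Tr(X^iEX^lE)
 =\frac{jh^2}{\theta_t^2}\sum_{e\in A_t}\ \sum_{i+l=2j-2}\mu_i(e)\mu_l(e).
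\end{equation}
Fix $e\in A_t$. For odd $i$ and $l$, Cauchy--Schwarz and AM--GM give
$|\mu_i\mu_l|\le\frac12(\mu_{i-1}\mu_{l+1}+\mu_{i+1}\mu_{l-1})$. Let
$j'=\lfloor j/2\rfloor$. For $j'\le l\le j-1$ we have
$\mu_{2l}\le\mu_{2j'}+\mu_{2j-2}$, since the same inequality holds for powers
of a real number. As $\sum_{i\le k}\mu_{2i}=s_e\le\delta$,
\[
 \sum_{i+l=2j-2}\mu_i\mu_l
 \le2\sum_{i+l=j-1}\mu_{2i}\mu_{2l}
 \le4\sum_{\substack{i+l=j-1\\ i\le l}}\mu_{2i}\mu_{2l}
 \le4\delta(\mu_{2j'}+\mu_{2j-2}).
\]
By induction and \eqref{eq:iso}, $\sum_e\mu_{2l}(e)\le n/(l+1)^2$ for
$0\le l\le k$. This is at most $4\Gamma^{2j}$ for $l=j'$ and for $l=j-1$. So
\eqref{eq:second} is at most $32j\eta^2\Gamma^{2j}$.

Lemma~\ref{lem:signs}(a) and \eqref{eq:iso} give
$\E\|E\|_{2j}^{2j}\le n(2j\eta^2)^j$. Also $\|X\|_{2j}^{2j}\le n$. By
H\"older's inequality, a word with $r$ factors $E$ has expected trace at most
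$\|X\|_{2j}^{2j-r}\,\E\|E\|_{2j}^r\le n(\sqrt{2j}\,\eta)^r$. There are at most
$(2j)^r$ such words. Those with $r\ge4$ therefore contribute at most
\[
 n\sum_{r\ge4}\bigl((2j)^{3/2}\eta\bigr)^r\le128j^6\eta^4n
 \le(512j^7\eta^2)\,j\eta^2\Gamma^{2j}\le j\eta^2\Gamma^{2j},
\]
where we used $512\eta^2\le h^2\le k^{-8}$. Altogether,
\[
 \E\Tr(X+E)^{2j}\le\Gamma^{2j}(1+33j\eta^2)\le\Gamma^{2j}(1+h^2/16)^{2j},
\]
and so $\E\|X+E\|_{2j}\le\Gamma(1+h^2/16)$.

The function $\sigma\mapsto\|X+E\|_{2j}$ is convex, and it is $\eta$-Lipschitz
by \eqref{eq:frob}. By Talagrand's inequality it exceeds its mean by
$O(\sqrt{\log n})$ with high probability. This is less than $\Gamma h^2/16$,
because $h\ge1/\log n$ and $\Gamma\ge n^{1/(2k)}/2$ grows faster than every
power of $\log n$.
\end{proof}

\section{Iterating the walk}\label{sec:iterate}

We first apply the walk to a graph that is within a polylogarithmic factor of
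the target size. We then reduce to this case by sampling.

\begin{lemma}\label{lem:iterate}
Given a simple graph with $p_0\le n\eps^{-2}\log^3n$ edges, we can find with
high probability an $\eps$-sparsifier with $O(n/\eps^2)$ edges in time
$\tO(p_0\log n+n\eps^{-2}\log^2n)$. Each surviving edge keeps at least a $1/n$
fraction of its weight.
\end{lemma}

\begin{proof}
Let $C_0$ and $C_1$ be large constants. While there are $p>C_0n/\eps^2$ edges,
build a whitening map, apply Theorem~\ref{thm:walk}, and multiply each $w_e$
by $1+x_e$. Each phase deletes a quarter of the edges, so the number of phases
is at most some $K=O(\log\log n)$ known in advance. Use
\[
 B=\max\Bigl\{k^4,\
   \bigl\lceil C_1K\eps^{-1}\min\{1,\sqrt{n\log n/p}\}\bigr\rceil\Bigr\}.
\]
The second term is $O(K\sqrt{\log n})$, so $B\le\log n$ as required. The error
of a phase is $O(\sqrt{n/p}+\eps/(C_1K))$. The first terms sum geometrically
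to $O(\eps/\sqrt{C_0})$, so the errors sum to at most $\eps/2$ for large $C_0$
and $C_1$.

Since $\min\{1,n\log n/p\}(p+n\log n)\le2n\log n$, a phase costs
$\tO(p\log n+n\eps^{-2}\log^2n)$, including Lemma~\ref{lem:whiten}. A
surviving weight shrinks by a factor of at most $(\log n)^K\le n$ over all
phases.
\end{proof}

\subsection{Sampling at constant cost per edge}\label{sec:sample}

\begin{theorem}\label{thm:sample}
Let $G$ be a simple graph with $p\ge n$ edges and weights in $[1,n^{O(1)}]$,
and put $\gamma=\log(p/n)+\log\log n$. With high probability we can find an
$\eps$-sparsifier with $O(n/\eps^2)$ edges and weights in
$[n^{-O(1)},n^{O(1)}]$ in time
\[
 O(p)+\tO(\gamma^2n\eps^{-2}\log^2n).
\]
\end{theorem}

The algorithm is recursive, and it returns any graph with at most $n/\eps^2$
edges unchanged. So assume $p>n/\eps^2$, which implies $\eps^{-2}\le n$.

\paragraph{Two bounds on the resistances.}
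Form $G'$ by keeping each edge of $G$ independently with probability $1/2$, at
its original weight. Recursively find a $\frac12$-sparsifier of $G'$ with
$O(n)$ edges. Replace each of its weights $w$ by the power of two in
$(w/4,w/2]$. The resulting graph $H$ satisfies
\[
 \tfrac18L_{G'}\preceq L_H\preceq L_{G'}\preceq L_G .
\]
Write $\Res_H(e)$ for the effective resistance in $H$ between the endpoints of
$e$, which is infinite if they are not connected. Apply the low-stretch tree
theorem of Abraham and Neiman \cite{AN} to $H$, with reciprocal weights as
lengths. In $O(n\log n\log\log n)$ time it gives a spanning forest $T$ of $H$
whose total stretch $\Tr(L_T^\dagger L_H)$ is $O(n\log n\log\log n)$. For
$e\in E(G)$ define
\[
 r_e=\min\{1,w_e\Res_H(e)\},\qquad \tau_e=\min\{1,w_e\Res_T(e)\}.
\]
Then $w_e\Res_G(e)\le r_e\le\tau_e$. Lowest common ancestor queries give each
$\tau_e$ in constant time. We claim that, with high probability,
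\begin{equation}\label{eq:totals}
 \sum_{e\in E(G)}r_e=O(\gamma n),\qquad
 \sum_{e\in E(G)}\tau_e=O(\gamma n\log n).
\end{equation}

The corresponding sums over $G'$ are at most $\Tr(L_H^\dagger L_{G'})\le8n$
and $\Tr(L_T^\dagger L_{G'})\le8\Tr(L_T^\dagger L_H)$. To pass to $G$, count
the possible pairs $(H,T)$ before drawing $G'$. A pair is specified by $O(n)$
edges of $G$, one of $O(\log n)$ weights for each, and a subset of these
edges. So there are $e^{O(\gamma n)}$ pairs. For a fixed pair, either sum in
\eqref{eq:totals} has fixed terms in $[0,1]$. If its value is $S$, then the
part over $G'$ is below $S/4$ with probability at most $e^{-S/16}$. By a union
bound, for all pairs at once, each sum over $G$ is at most four times the sum
over $G'$ plus $O(\gamma n)$. This proves \eqref{eq:totals}.

\paragraph{Reading one coordinate.}
Keep unchanged all edges that join different components of $H$. They have
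$r_e=1$, so there are $O(\gamma n)$ of them. For the others, build a whitening
map $R$ for $H$, draw a sketch $\Xi$, and compute the matrix $\Xi R$. This
takes $O(n\log^2n)$ time. Let $\beta=C\eps^{-2}\log n$ for a large constant
$C$, and define
\[
 t_e=\lceil\beta\tau_e\rceil,\qquad
 \pi_{e,j}=\min\bigl\{1,\ \beta qw_e(\Xi Rb_e)_j^2/t_e\bigr\},\qquad
 \pi_e=\frac1q\sum_{j=1}^q\pi_{e,j}.
\]
Run $t_e$ independent trials for $e$. A trial picks $j$ uniformly and succeeds
with probability $\pi_{e,j}$. It takes constant time and succeeds with
probability exactly $\pi_e$. Only after a success do we compute $\pi_e$, in
$O(\log n)$ time, and add weight $w_e/(t_e\pi_e)$ to $e$ in the sample.

Since $\beta r_e\le t_e\le2\beta$, the two parts of \eqref{eq:sketch} give
\[
 \frac{\alpha\beta r_e}{48}\le t_e\pi_e\le2\beta r_e .
\]
The sampled Laplacian has mean $L_G$. After conjugation by $L_G^{\dagger/2}$,
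a successful trial contributes a positive semidefinite matrix of norm
$w_e\Res_G(e)/(t_e\pi_e)=O(1/\beta)$. The total variance is therefore at most
$O(1/\beta)I$. For large $C$, matrix Bernstein gives relative error at most
$\eps/4$.

\paragraph{Proof of Theorem~\ref{thm:sample}.}
By \eqref{eq:totals} there are at most $p+O(\beta\gamma n\log n)$ trials, and
with high probability $O(\beta\gamma n)$ successes. Sampling thus takes
$O(p+\gamma n\eps^{-2}\log^2n)$ time and leaves $O(\gamma n\eps^{-2}\log n)$
edges. Since $\gamma=O(\log n)$, Lemma~\ref{lem:iterate} applies to the sample
with accuracy $\eps/4$. It returns an $\eps$-sparsifier of $G$ in
$\tO(\gamma n\eps^{-2}\log^2n)$ time. The weights lie between $1/(2\beta n)$
and $2\Tr L_G$. With high probability $G'$ has at most $2p/3$ edges, so the
recursion has depth $O(\gamma)$ and its edge counts sum to $O(p)$.\qed

\section{Sparsifying an arbitrary graph}\label{sec:graph}

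Remove loops and merge parallel edges by radix sort in $O(m+n)$ time. If at
most $n/\eps^2$ edges remain, return them. We may now assume that
$n/\eps^2<m\le n^2/2$, and in particular $\eps\ge n^{-1/2}$.

\paragraph{Bounding the weights.}
We reduce to polynomially bounded weights by contracting much heavier edges, a
device from \cite{BK,ST}. Compute a maximum-weight spanning forest in
$O(m+n\log n)$ time, and let $U=n^7$. Let $W_1$ be the largest forest weight,
and let $W_{j+1}$ be the largest forest weight that is at most $W_j/U$. Let
$F_j$ consist of the forest edges heavier than $W_j/U$, with
$F_0=F_{-1}=\varnothing$. The \emph{level} of an edge is the least $j$ for
which $F_j$ connects its endpoints. By maximality of the forest, an edge of
level $j$ has weight at most $W_j$. Every edge of $F_{j-2}$ has weight at
least $UW_j$.

Fix $f$ with $f^\top L_Gf=1$. By Cauchy--Schwarz, $f$ changes by at most
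$\sqrt{n/W}$ along a path whose weights are all at least $W$. Thus an edge of
level $j$ and weight below $W_j/U^2$ has energy at most $n/U$. Delete all such
edges, losing energy at most $n^{-4}$.

Choose a representative vertex in each component of each $F_j$. For every
remaining edge of level $j$, move its endpoints to their representatives in
$F_{j-2}$. They stay distinct, and the difference of $f$ across the edge
changes by at most $2\sqrt{n/(UW_j)}$. Let $m_j$ count the edges of level $j$,
and consider any weights whose total on level $j$ is at most $2m_jW_j$ for all
$j$. By the triangle inequality, moving the endpoints changes the square root
of the energy under these weights by at most
\begin{equation}\label{eq:move}
 \Bigl(\sum_j2m_jW_j\cdot\frac{4n}{UW_j}\Bigr)^{1/2}\le\frac2{n^2}.
\end{equation}

Let $G_j$ be the graph formed by the moved edges of level $j$. Each of its
vertices represents a component of $F_{j-2}$ that is merged with another in
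$F_j$. It therefore has at most $2|F_j\setminus F_{j-2}|$ vertices, and these
counts sum to at most $4n$. Scale $G_j$ by $U^2/W_j$ and merge parallel edges,
remembering one original edge for each. Let $G^*$ be the disjoint union of the
results, padded to $4n$ vertices. It is simple and has weights in
$[1,n^{16}]$.

An $(\eps/2)$-sparsifier of $G^*$ gives one of every $G_j$. Taking traces
shows that its total weight on level $j$, after undoing the scaling, is at
most $2m_jW_j$. Put its weights on the remembered original edges. Applying
\eqref{eq:move} to the old and the new weights shows that this subgraph of $G$
has relative error $\eps/2+O(n^{-2})\le\eps$.

To build $G^*$, arrange the $O(n)$ distinct components of the forests $F_j$ by
inclusion. The lowest common ancestor of the endpoints of an edge gives its
level $j$. The component of an endpoint in $F_{j-2}$ is the child or
grandchild of this ancestor on the path to that endpoint. Lowest common
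ancestor and level ancestor queries take constant time after $O(n\log n)$
preprocessing, so the reduction takes $O(m+n\log n)$ time.

\paragraph{Proof of Theorem~\ref{thm:main}.}
It remains to find an $(\eps/2)$-sparsifier of $G^*$. We now write $n$ for its
number of vertices, which changes the bounds only by constant factors. Let
$C_2$ be a large constant, and run Algorithm~\ref{alg:main}.

\begin{algorithm}
\caption{Sparsifying $G^*$}\label{alg:main}
\begin{enumerate}[itemsep=2pt,topsep=3pt]
\item While the current graph has $p>\max\{C_2n/\eps^2,\,n\log^9n\}$ edges, do
the following.
\begin{enumerate}[label=(\alph*),itemsep=2pt]
\item Find a $\frac12$-sparsifier of the current graph by
Theorem~\ref{thm:sample}. Build a whitening map $R$ for this sparsifier by
Lemma~\ref{lem:whiten}.
\item Reweight the current graph by Theorem~\ref{thm:dense}, using the map
$R/2$.
\end{enumerate}
\item If more than $C_2n/\eps^2$ edges remain, apply Theorem~\ref{thm:sample}
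with accuracy $\eps/8$.
\end{enumerate}
\end{algorithm}

The map $R/2$ is a whitening map for the current graph, with constant
$\alpha/6$. Each phase of step~1 deletes a fifth of the edges and multiplies
the other weights by numbers in $[1,2]$. Hence there are $O(\log n)$ phases,
and the weights stay in $[1,n^{O(1)}]$. The errors of these phases sum
geometrically to $O(\eps/\sqrt{C_2})\le\eps/8$. Together with step~2, the
relative error is at most $\eps/2$, and $O(n/\eps^2)$ edges remain.

A phase of step~1 costs $O(p)+\tO(n\log^4n)=O(p)$, so step~1 takes $O(m)$ time
in total. Step~2 runs only if $C_2n/\eps^2<p\le n\log^9n$. In that case
$\eps^{-2}\le C_2^{-1}\log^9n$ and $\gamma=O(\log\log n)$, and the step costs
$O(m)+\tO(n\eps^{-2}\log^2n)$. Adding $O(m+n\log n)$ for the reduction gives
the stated bound, which is $O(m)$ when $m\ge n\log^{12}n$. If
$\eps\le\log^{-5}n$, then step~2 never runs, and $m>n/\eps^2$ absorbs the term
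$n\log n$. The time is then $O(m+n)$ as well.\qed

\begin{thebibliography}{CLMMPS15}
\bibitem[Ach03]{Ach} D.~Achlioptas. Database-friendly random projections:
Johnson--Lindenstrauss with binary coins. \emph{J. Comput. Syst. Sci.} 66,
2003.
\bibitem[AN19]{AN} I.~Abraham and O.~Neiman. Using petal-decompositions to
build a low stretch spanning tree. \emph{SIAM J. Comput.} 48, 2019.
\bibitem[BBvH23]{BBvH} A.~Bandeira, M.~Boedihardjo, and R.~van Handel. Matrix
concentration inequalities and free probability. \emph{Invent. Math.} 234,
2023.
\bibitem[BJM23]{BJM} N.~Bansal, H.~Jiang, and R.~Meka. Resolving matrix
Spencer conjecture up to poly-logarithmic rank. \emph{STOC}, 2023.
\bibitem[BK96]{BK} A.~Bencz\'ur and D.~Karger. Approximating $s$-$t$ minimum
cuts in $\tilde O(n^2)$ time. \emph{STOC}, 1996.
\bibitem[BLM13]{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart.
\emph{Concentration Inequalities}. Oxford University Press, 2013.
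\bibitem[BSS12]{BSS} J.~Batson, D.~Spielman, and N.~Srivastava.
Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41, 2012.
\bibitem[BvH24]{BvH} T.~Brailovskaya and R.~van Handel. Universality and sharp
matrix concentration inequalities. \emph{Geom. Funct. Anal.} 34, 2024.
arXiv:2201.05142.
\bibitem[CLMMPS15]{CLM} M.~Cohen, Y.~T. Lee, C.~Musco, C.~Musco, R.~Peng, and
A.~Sidford. Uniform sampling for matrix approximation. \emph{ITCS}, 2015.
\bibitem[JRT24]{JRT} A.~Jambulapati, V.~Reis, and K.~Tian. Linear-sized
sparsifiers via near-linear time discrepancy theory. \emph{SODA}, 2024.
\bibitem[JSSTZ25]{JSSTZ} A.~Jambulapati, S.~Sachdeva, A.~Sidford, K.~Tian, and
Y.~Zhao. Eulerian graph sparsification by effective resistance decomposition.
\emph{SODA}, 2025.
\bibitem[KLP12]{KLP} I.~Koutis, A.~Levin, and R.~Peng. Faster spectral
sparsification and numerical algorithms for SDD matrices. arXiv:1209.5821,
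2012.
\bibitem[KLPSS16]{KLPSS} R.~Kyng, Y.~T. Lee, R.~Peng, S.~Sachdeva, and
D.~Spielman. Sparsified Cholesky and multigrid solvers for connection
Laplacians. \emph{STOC}, 2016. Full version arXiv:1512.01892.
\bibitem[LS17]{LS} Y.~T. Lee and H.~Sun. An SDP-based algorithm for
linear-sized spectral sparsification. \emph{STOC}, 2017.
\bibitem[MJCFT14]{MJCFT} L.~Mackey, M.~Jordan, R.~Chen, B.~Farrell, and
J.~Tropp. Matrix concentration inequalities via the method of exchangeable
pairs. \emph{Ann. Probab.} 42, 2014.
\bibitem[PSZZ26]{PSZZ} R.~Peng, S.~Sachdeva, P.~Zhang, and Y.~Zhao. Nested
effective resistance partitions and Eulerian sparsification. arXiv:2612.03239,
2026.
\bibitem[RR20]{RR} V.~Reis and T.~Rothvoss. Linear size sparsifier and the
geometry of the operator norm ball. \emph{SODA}, 2020.
\bibitem[SS11]{SS} D.~Spielman and N.~Srivastava. Graph sparsification by
effective resistances. \emph{SIAM J. Comput.} 40, 2011.
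\bibitem[ST11]{ST} D.~Spielman and S.-H. Teng. Spectral sparsification of
graphs. \emph{SIAM J. Comput.} 40, 2011.
\bibitem[Tro12]{Tro} J.~Tropp. User-friendly tail bounds for sums of random
matrices. \emph{Found. Comput. Math.} 12, 2012.
\bibitem[Vau26]{V} T.~Vaughn. Linear-size spectral sparsification by sign
descent. arXiv:2611.27907, 2026.
\end{thebibliography}
\end{document}
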